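\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{teoalpha}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\newtheorem{exa}[teo]{Example}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{{\overline{\mathbb Q}}}
\newcommand{\Kb}{{\overline K}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\A}{A}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Fr}{Fr}
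\DeclareMathOperator{\cl}{cl}

\title{Algebraic equivalence is not generated by curves of bounded genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Weil, every algebraically trivial cycle can be parameterized by a curve, or by an abelian variety. We show that on a fixed variety these parameter spaces cannot be bounded, even if one allows sums of cycles and ignores torsion. This happens for one-cycles on the product of two very general polarized K3 surfaces of degree at least four. It also happens on the fourth power of a CM elliptic curve, over every algebraically closed field of characteristic zero other than $\Qb$. In the latter case the parameter spaces one cannot do without include simple factors of modular Jacobians, of arbitrarily large dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a smooth projective variety over an algebraically closed field $k$. The group $\A^i(Y)\subseteq \CH^i(Y)$ of algebraically trivial cycle classes consists of the differences $Z_{t_1}-Z_{t_0}$, where $t_0,t_1$ are points of a smooth connected variety $T$ and $Z\in\CH^i(T\times Y)$. Weil \cite[Lem.~9]{weil} showed that $T$ can be taken to be a smooth projective curve, or an abelian variety. Achter, Casalaina-Martin and Vial \cite{ACMV} extended this to perfect fields.

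In these results the parameter space depends on the cycle. In this paper we ask which parameter spaces are needed once $Y$ is fixed. Let $\A^i_g(Y)$ be the subgroup \emph{generated} by the classes $Z_{t_1}-Z_{t_0}$ with $T$ a smooth projective curve of genus at most $g$. These subgroups interpolate between rational and algebraic equivalence:
\[
0=\A^i_0(Y)\subseteq \A^i_1(Y)\subseteq \A^i_2(Y)\subseteq\cdots,\qquad \bigcup_g \A^i_g(Y)=\A^i(Y).
\]
The chain reaches $\A^i(Y)$ whenever this group is generated by finitely many families. This is the case for divisors. It is also the case for zero-cycles, in spite of Mumford's theorem \cite{mumford} that their Chow group can be infinite-dimensional. Over $\Qb$, the Bloch--Beilinson conjecture implies that the chain reaches $\A^i(Y)$ up to torsion, for every $i$ (Remark \ref{R:BB}). Our first result is that this fails over every larger field.

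\begin{teoalpha}[Corollary \ref{C:genus}, Theorem \ref{T:K3}]\label{T:A}
The group $\A^i(Y)/\A^i_g(Y)$ has infinite rank for every $g$ in each of the following cases.
\begin{enumerate}
\item The field $k$ has characteristic zero and is not algebraic over $\Q$, the variety $Y$ is the $d$-th power of the elliptic curve $y^2=x^3-x$, and $3\le i\le d-1$.
\item The field $k$ is $\CC$, the variety $Y$ is the product of a very general pair of polarized K3 surfaces of any given degrees $\ge4$, and $i=3$.
\end{enumerate}
\end{teoalpha}

One may view this as a counterpart, inside $\A^i(Y)$, of Clemens' theorem \cite{clemens} that cycles modulo algebraic equivalence need not have finite rank. Note that infinite rank alone does not give large genus. For instance, multiplying Clemens' cycles by a moving point of a curve produces infinitely many families, but all of them have the same parameter curve.

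\medskip

Theorem \ref{T:A} comes from a more precise statement, which exhibits abelian varieties that must occur in the parameter spaces.

\begin{teoalpha}[Theorem \ref{T:main}, Example \ref{E:powers}]\label{T:B}
Let $k$, $Y$ and $i$ be as in Theorem \ref{T:A}(1). There is a constant $c>0$ with the following property. For every sufficiently large prime $\ell$, and every prime $n$ with $n\equiv1\pmod\ell$ and $n\equiv3\pmod4$, the modular Jacobian $J_0(n)$ has an absolutely simple abelian subvariety $P$ with $\dim P\ge c\log\ell$, and there is a surjective homomorphism
\[
\phi:\A^i(Y)\longrightarrow P(k)/P(\Qb)
\]
that kills every class $Z_{t_1}-Z_{t_0}$ parameterized by a smooth connected projective variety $T$ over $k$ with $\Hom(\Alb T,P_k)=0$.
\end{teoalpha}

Thus abelian varieties whose simple factors have bounded dimension do not suffice as parameter spaces, and neither do projective varieties of bounded irregularity. The same statement holds for one-cycles on the square of a certain K3 surface over $\Q$, a fourfold all of whose intermediate Jacobians vanish. We do not treat codimension $2$ or positive characteristic. Since $\phi$ is only defined modulo $P(\Qb)$, it is not a regular homomorphism, and we make no claim about the existence of algebraic representatives in the sense of \cite{murre}.

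The proof has three parts. First, we spread a cycle out over $\Qb$ and extract $\phi$ from the Abel--Jacobi class of the spread (\S\ref{S:detect}). This way of detecting cycles in transcendence degree one appears for zero-cycles in \cite{GGP}. As in Nori's work \cite{nori}, the key is to use a piece of cohomology whose Hodge level is too large to come from the parameter space.

Second, we construct families with non-zero Abel--Jacobi class (\S\ref{S:modular}). The cycles are graphs of $n$-isogenies between the fibers of an elliptic modular surface. They are a variant, in weights $(2,3,3)$, of the diagonal cycles of \cite{GS,DRo}. We evaluate their Abel--Jacobi class at a cuspidal point of order $\ell$ on $J_0(n)$. The result is a class of the type introduced by Flach \cite{flach} and Mildenhall \cite{mildenhall}, and their method shows that it is ramified at $n$. Congruences between diagonal cycles and Beilinson--Flach classes have been studied by Rivero and Rotger \cite{RR}, and the use of $\ell$-adic Abel--Jacobi maps to show that a cycle has infinite order goes back to Bloch \cite{bloch}. The point of the congruence here is that it places the class on an Eisenstein factor of $J_0(n)$, in the sense of Mazur \cite{mazur}, and such a factor has large dimension when $\ell$ is large.

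Third, graphs of isogenies deform together with the elliptic curves. This lets us pass from the modular surface to very general K3 surfaces (\S\ref{S:K3}).

\subsection*{Notation and conventions}
All ground fields have characteristic zero, except for the reduction modulo $n$ in \S\ref{S:surface} and \S\ref{S:modular}. For cycles we follow \cite{fulton}. If $C$ is a smooth projective curve and $Z\in\CH^i(C\times Y)$, then $Z_*:J(C)(k)\to\A^i(Y)$ is the induced homomorphism. We fix an embedding $\Qb\subset\CC$. The notation $H^*(Y)$ refers to Betti cohomology or to geometric \'etale cohomology, according to the coefficients. When we mean \'etale cohomology over a field $F$ we write $H^*(Y_F)$.

For $Y$ smooth and projective over a number field $F$, cycles have classes in continuous \'etale cohomology \cite{jannsen}. The Hochschild--Serre filtration $\mathrm F^\bullet$ is compatible with pull-back, push-forward and cup product. A homologically trivial cycle of codimension $r$ has class in $\mathrm F^1$. Its image in $H^1(F,H^{2r-1}(Y,\Z_\ell(r)))$ is its Abel--Jacobi class $\AJ$, which vanishes exactly when the cycle class lies in $\mathrm F^2$. The same holds with $\Q_\ell$-coefficients.

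\section{The elliptic modular surface of level four}\label{S:surface}

This section introduces the fourfold used in the proofs, and records three facts about its cohomology.

\medskip

Let $B$ be the moduli scheme over $\Z[1/2]$ of pairs $(E,\alpha)$, where $E$ is an elliptic curve and $\alpha:\mu_4\times\Z/4\to E[4]$ is an isomorphism compatible with the Weil pairing. Let $\mathcal S^\circ\to B$ be the universal curve, and let $S$ be the minimal smooth projective model of $\mathcal S^\circ_\Q$. This is Shioda's modular surface of level four \cite{shioda}. It is a K3 surface with six singular fibers, of type $I_4$, and $H^{2,0}(S)$ corresponds to the weight three cusp form $\eta^6$.

The zero section and the fiber components span a lattice of rank $20$. Hence
\[
H^2(S,\Q)=\NS(S_\Qb)_\Q\oplus \mathsf t,\qquad \mathsf t_\CC=H^{2,0}(S)\oplus H^{0,2}(S).
\]
The automorphism $(\zeta,a)\mapsto(\zeta\sqrt{-1}^{\,a},a)$ of $\mu_4\times\Z/4$ induces an automorphism $\iota$ of $S$. It is defined over $\Q(\sqrt{-1})$, and its Galois conjugate is $\iota^{-1}$. Since $\eta^6(\tau+1)=\sqrt{-1}\,\eta^6(\tau)$, we have $\iota^2=-1$ on $\mathsf t$. Throughout the paper we set
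\[
X=S\times S,\qquad V=\ker(\iota\otimes\iota+1\mid \mathsf t\otimes \mathsf t)\subset H^4(X,\Q),
\]
and we let $\pi$ be the orthogonal projector of $H^*(X,\Q)$ onto $V$. The integral cohomology of $X$ is torsion-free and vanishes in odd degree.

\begin{lem}\label{L:V}
We have $V_\CC=H^{4,0}(X)\oplus H^{0,4}(X)$. There are an integer $m>0$ and a correspondence $\Pi\in\CH^4(X\times X)$, defined over $\Q$, that acts on cohomology as $m\pi$.
\end{lem}

\begin{proof}
The eigenvalues of $\iota$ on $H^{2,0}$ and $H^{0,2}$ are the two square roots of $-1$, which gives the first claim. The projector $\pi_{\mathsf t}$ onto $\mathsf t$ is the diagonal of $S$ minus a combination of products of algebraic classes. So $\pi=\frac12(1-\iota\otimes\iota)(\pi_{\mathsf t}\otimes\pi_{\mathsf t})$ is algebraic over $\Qb$. Its $\ell$-adic class is Galois invariant, because $\iota\otimes\iota$ is an involution of $\mathsf t\otimes \mathsf t$. Clear denominators and take a norm to $\Q$.
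\end{proof}

For a prime $\ell\nmid m$, the projector $\pi$ acts on cohomology with coefficients in $\Z_\ell$ or $\Z/\ell$. We put
\[
L=\pi H^4(X,\Z_\ell(3)),
\]
a Galois stable lattice in $V_\ell(3)$, where $V_\ell=V\otimes\Q_\ell$. We write $\sigma_p$ for an arithmetic Frobenius element at $p$.

\begin{lem}\label{L:aux}
There is a prime $p$ of good reduction for $S$ such that $(\sigma_p-1)(\sigma_p-p)$ is invertible on $L/\ell L$ for all sufficiently large $\ell$.
\end{lem}

\begin{proof}
Let $p\equiv1\pmod4$ be a prime of good reduction. On $\mathsf t_\ell(1)$, the element $\sigma_p$ is an isometry commuting with $\iota$. So it has eigenvalues $\beta,\beta^{-1}$ on the two eigenlines of $\iota$. By the Weil conjectures, $\beta+\beta^{-1}$ is a rational number independent of $\ell\neq p$, and $|\beta|=1$. On $V_\ell(2)$ the element $\sigma_p$ is semisimple with eigenvalues $\beta^{\pm2}$.

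Suppose $\beta^2=1$ for all such $p$. By Chebotarev's theorem the Galois group of $\Q(\sqrt{-1})$ then acts trivially on $V_\ell(2)$. This is impossible, since the Hodge--Tate weights of $V_\ell(2)$ are $\pm2$, by Lemma \ref{L:V} and \cite{faltings}. So we may choose $p$ with $\beta^2\ne1$. The characteristic polynomial $\chi\in\Q[x]$ of $\sigma_p$ on $V_\ell(3)$ has roots $p\beta^{\pm2}$. Therefore $\chi(1)\chi(p)$ is a non-zero rational number independent of $\ell$, and it is an $\ell$-adic unit for large $\ell$.
\end{proof}

We fix such a prime $p$. For $n$ a large prime, $S$ has a smooth projective model $\mathcal S\supset\mathcal S^\circ$ over $\Z_{(n)}$. Each geometric component of $\mathcal S\smallsetminus\mathcal S^\circ$ in characteristic $n$ is a smooth rational curve that lifts to characteristic zero. We set $\mathcal X=\mathcal S\times\mathcal S$ and $\mathcal X^\circ=\mathcal S^\circ\times\mathcal S^\circ$, and we identify the cohomology of the geometric fibers of $\mathcal X$ by specialization.

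\begin{lem}\label{L:frob}
Let $\ell$ be sufficiently large, and let $n>\ell$ be a prime with $n\equiv3\pmod4$. In $H^4(\mathcal X_{\overline\F_n},\Z/\ell(2))$:
\begin{enumerate}
\item $\pi$ kills the class of every surface disjoint from $\mathcal X^\circ$;
\item $\pi$ does not kill the class of the graph $\Gamma_{\Fr}$ of the Frobenius endomorphism of $\mathcal S_{\F_n}$.
\end{enumerate}
\end{lem}

\begin{proof}
For large $\ell$, the intersection of $\mathsf t_\ell$ with $H^2(S,\Z_\ell)$ is a unimodular orthogonal direct summand $\Lambda$.

(1) Up to exchanging the factors, such a surface lies in $D\times\mathcal S_{\overline\F_n}$ for a boundary component $D\cong\PP^1$. Its class is then a sum of terms $[D]\otimes x$ and $[\mathrm{pt}]\otimes x$. As $D$ lifts to characteristic zero, $\pi_{\mathsf t}[D]=0$.

(2) Ignoring Tate twists, identify $\Lambda\otimes\Lambda$ with $\End(\Lambda)$. Then $\iota\otimes\iota$ acts as conjugation by $\iota$. The component of $\cl(\Gamma_{\Fr})$ in $\End(\Lambda)$ is the geometric Frobenius $\Phi$. Since $n$ is inert in $\Q(\sqrt{-1})$, we have $\Phi\iota=\iota^{-1}\Phi=-\iota\Phi$. Thus $\Phi\in V_\ell$, and $\pi\cl(\Gamma_{\Fr})=\Phi$. Finally $\Phi$ is an automorphism of $\Lambda$, so it is non-zero modulo $\ell$.
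\end{proof}

\section{Algebraic equivalence: bounding the genus}\label{S:genus}

In this section we discuss the cases where curves of bounded genus suffice, and show that the genus filtration is compatible with specialization.

\begin{dfn}
Let $Y$ be a smooth quasi-projective variety over an algebraically closed field $k$. We let $\A^i_g(Y)\subseteq\CH^i(Y)$ be the subgroup generated by the classes $Z_{t_1}-Z_{t_0}$, where $C$ is a smooth connected projective curve of genus at most $g$, where $Z\in\CH^i(C\times Y)$, and where $t_0,t_1\in C(k)$.
\end{dfn}

Taking closures of cycles shows that $\A^i_g(Y)\to\A^i_g(Y^\circ)$ is surjective for $Y^\circ\subseteq Y$ open.

\begin{pro}\label{P:bounded}
Let $Y$ be smooth and projective. If $\A^i(Y)$ is generated by the differences of fibers of finitely many families over smooth connected projective varieties, then $\A^i(Y)=\A^i_g(Y)$ for some $g$. This applies when $i=1$ or $i=\dim Y$.
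\end{pro}

\begin{proof}
Embed a parameter space $T$ in projective space. By Bertini's theorem, any two points of $T$ lie on a smooth connected curve cut out in $T$ by $\dim T-1$ quadrics. The genus of this curve depends only on $T$ and the embedding. For $i=1$ use the Poincar\'e bundle, and for $i=\dim Y$ use the diagonal.
\end{proof}

\begin{rem}\label{R:BB}
Over $\Qb$, the Abel--Jacobi map is conjectured to be injective up to torsion \cite{beilinson}. The Abel--Jacobi image of $\A^i(Y)$ is already reached by a single family over a curve. So the conjecture implies that $\A^i(Y)/\A^i_g(Y)$ is torsion for large $g$. The hypothesis on $k$ in Theorem \ref{T:A}(1) is therefore expected to be necessary.
\end{rem}

\begin{rem}\label{R:rank}
If $\A^i(Y)/\A^i_g(Y)$ has finite rank for one $g$, then it is torsion for all large $g$. To prove Theorem \ref{T:A} it is thus enough to find, for each $g$, one element of infinite order in this quotient.
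\end{rem}

In the next lemma, and again in \S\ref{S:K3}, we write $R=\CC[[t]]$ and $K=\CC((t))$.

\begin{lem}\label{L:sp}
Let $\mathcal Y$ be a smooth quasi-projective $R$-scheme. The specialization map $\CH^i(\mathcal Y_\Kb)\to\CH^i(\mathcal Y_\CC)$ of \cite[\S20.3]{fulton} sends $\A^i_g$ into $\A^i_g$.
\end{lem}

\begin{proof}
Let $C$, $Z$, $t_0$, $t_1$ be given over $\Kb$. After a finite extension of $R$, they are defined over $K$. Choose a regular projective model $\mathcal C$ of $C$ whose special fiber has smooth components. Extend the $t_j$ to sections, and extend $Z$ to a cycle $\mathcal Z$ on $\mathcal C\times_R\mathcal Y$. By functoriality of Gysin maps, $Z_{t_j}$ specializes to the fiber of $\mathcal Z$ over the closed point of the section $t_j$. These two closed points are joined by a chain of components of the special fiber, each of genus at most $g$. Restricting $\mathcal Z$ to these components proves the claim.
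\end{proof}

\section{Algebraic equivalence: detecting the parameter spaces}\label{S:detect}

We return to $X=S\times S$, and fix a prime $\ell$. We show that an abelian variety is needed as a parameter space as soon as it carries a non-zero Abel--Jacobi class with values in $V$.

\subsection{An invariant of families}
For an abelian variety $A$ over $\Qb$, with $\ell$-adic Tate module $T_\ell A$, put
\[
\mathsf H(A)=\varinjlim_F H^1\big(F,\Hom(T_\ell A,V_\ell(3))\big),
\]
where $F$ runs over the number fields containing a field of definition. This is an additive contravariant functor on abelian varieties up to isogeny. The transition maps are injective, by restriction and corestriction.

Let $W$ be a smooth connected projective variety over $\Qb$, and let $Z\in\CH^3(W\times X)$. We write $\Pi Z$ for the result of applying $\Pi$ on the factor $X$. Its class is a Hodge class of type $(3,3)$ in $H^2(W)\otimes V$. By Lemma \ref{L:V}, this space only has types $(a+4,b)$ and $(a,b+4)$ with $a,b\ge0$. Hence $\Pi Z$ is homologically trivial with rational coefficients. We define
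\[
\delta(Z)\in\mathsf H(\Alb W)
\]
to be the component of $\AJ(\Pi Z)$ with coefficients in $H^1(W,\Q_\ell)\otimes V_\ell(3)$. It is additive in $Z$, and commutes with pull-back along morphisms $W'\to W$.

\begin{lem}\label{L:delta}
We have $\delta(Z)=0$ in each of the following cases.
\begin{enumerate}
\item The restriction of $Z$ to the generic fiber of $W\times X\to W$ is torsion.
\item $Z=\Theta Z'$, where $Z'$ is a cycle on $W\times Y$, the variety $Y/\Qb$ is smooth and projective with no odd cohomology, and $\Theta$ is a correspondence from $Y$ to $X$ with $\pi\circ\Theta_*=0$ on cohomology.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A multiple of $Z$ is the push-forward of some $Z'\in\CH^2(D\times X)$, where $D$ is a resolution of a divisor of $W$. The class of $\Pi Z'$ has type $(2,2)$ and lies in $H^0(D)\otimes V$, so it is zero. The class $\AJ(\Pi Z')$ has coefficients in $H^3(D\times X)$, and no K\"unneth component of this group involves $H^4(X)$. Its push-forward therefore has no component in $H^1(W)\otimes V$.

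(2) The correspondence $\Pi\circ\Theta$ is homologically trivial on $Y\times X$, which has no odd cohomology. So its class lies in $\mathrm F^2$, and then so does the class of $\Pi\Theta Z'$.
\end{proof}

\subsection{A homomorphism on the Chow group}
Let $k\supseteq\Qb$ be algebraically closed. If $P$ is an abelian variety over $\Qb$, then $P(k)/P(\Qb)$ is uniquely divisible. It is non-zero when $P\neq0$ and $k\ne\Qb$.

\begin{pro}\label{P:phi}
Let $C$ be a smooth connected projective curve over $\Qb$, and let $Z\in\CH^3(C\times X)$. Let $P\subseteq J(C)$ be a simple abelian subvariety such that $\delta(Z)$ has non-zero restriction to $\mathsf H(P)$. Then there is a homomorphism $\phi:\CH^3(X_k)\to P(k)/P(\Qb)$ with the following properties.
\begin{enumerate}
\item For $b\in P(k)$, the element $\phi(Z_*b)$ is the class of $b$.
\item Let $T$ be a smooth connected projective variety over $k$ with $\Hom(\Alb T,P_k)=0$. Then $\phi(Z'_{t_1}-Z'_{t_0})=0$ for all $Z'\in\CH^3(T\times X_k)$ and $t_0,t_1\in T(k)$.
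\item If $\Psi\in\CH^4((X\times X)_\Qb)$ acts on $H^{4,0}(X)$ by an integer $r$, then $\phi\circ\Psi_*=r\phi$.
\item The map $\phi$ kills every curve contained in $D\times S_k$ or $S_k\times D$, where $D\subset S_k$ is a rational curve.
\end{enumerate}
\end{pro}

\begin{proof}
The space $\mathsf H(P)$ is a right vector space over the division algebra $\End(P)_\Q$, acting by pull-back. Choose an $\End(P)_\Q$-linear form $\lambda:\mathsf H(P)\to\End(P)_\Q$ that takes the restriction of $\delta(Z)$ to $1$. For any abelian variety $A$, composition identifies $\Hom(A,P)_\Q$ with the $\End(P)_\Q$-dual of $\Hom(P,A)_\Q$. So $\lambda$ extends uniquely to a natural transformation
\[
\lambda:\mathsf H(A)\to\Hom(A,P)_\Q,\qquad \lambda(x)\circ s=\lambda(s^*x)\quad\text{for all }s:P\to A.
\]

By spreading out and resolving singularities, every class in $\CH^3(X_k)$ has the form $\mathcal Z_w$. Here $W$ is a smooth connected projective variety over $\Qb$, the cycle $\mathcal Z$ lies in $\CH^3(W\times X)$, and $w\in W(k)$. We set
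\begin{equation}\label{E:phi}
\phi(\mathcal Z_w)=\lambda(\delta(\mathcal Z))\big(\alb_W(w)\big)\in P(k)/P(\Qb).
\end{equation}
This does not depend on the base point in $W(\Qb)$ used to define $\alb_W$.

We check that \eqref{E:phi} is well defined. By naturality, the right-hand side is unchanged if we pull $\mathcal Z$ back along a morphism $W'\to W$ and lift $w$ to $W'(k)$. Given two presentations $(W,\mathcal Z,w)$ and $(W',\mathcal Z',w')$, pass to a resolution of the $\Qb$-Zariski closure of $(w,w')$ in $W\times W'$. We may then assume that $W=W'$, and that $w=w'$ lies over the generic point. The kernel of $\CH^3(X_{\Qb(W)})\to\CH^3(X_k)$ is torsion. So if $\mathcal Z_w=\mathcal Z'_w$, then $\delta(\mathcal Z)=\delta(\mathcal Z')$ by Lemma \ref{L:delta}(1). The same reduction to a common $W$ shows that $\phi$ is additive.

(1) Apply \eqref{E:phi} with $W=C$ to the points of a divisor representing $b$. This gives $\phi(Z_*b)=\lambda(\delta(Z))(b)$, and $\lambda(\delta(Z))$ restricts to the identity of $P$.

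(2) Spread out $T$ over a $\Qb$-variety, and take a smooth projective compactification $W$ of the total space. After enlarging the base, $Z'$ is the pull-back of some $\mathcal Z\in\CH^3(W\times X)$ along the resulting morphism $j:T\to W_k$. Choose $N>0$ such that $N\lambda(\delta(\mathcal Z))$ is a homomorphism. Its composite with $\alb_W\circ j$ is a morphism $T\to P_k$, which is constant by hypothesis. Now apply \eqref{E:phi} to $j(t_0)$ and $j(t_1)$.

(3) The Hodge structures $V$ and $V^\perp\cap H^4(X)$ have no Hodge type in common. Hence $\pi\circ(\Psi_*-r)=0$, and Lemma \ref{L:delta}(2) applies with $Y=X$.

(4) Rational curves on a K3 surface do not move in characteristic zero, so $D$ is defined over $\Qb$. A multiple of the given curve is pushed forward from $Y_k$, where $Y=\PP^1\times S$. The image of $H^2(Y)$ in $H^4(X)$ has no component of type $(4,0)$ or $(0,4)$, so $\pi$ kills it. Again Lemma \ref{L:delta}(2) applies.
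\end{proof}

\section{Families of cycles over modular curves}\label{S:modular}

We now construct families to which Proposition \ref{P:phi} applies. In this section $\ell>\max(3,m,p)$ is a prime that is large enough for Lemmas \ref{L:aux} and \ref{L:frob}. We let $n$ be a prime with $n\equiv1\pmod\ell$ and $n\equiv3\pmod4$. We write $C=X_0(n)$ and $J=J_0(n)$, both over $\Q$.

\subsection{Graphs of isogenies}\label{S:graphs}
Let $B_n$ be the moduli scheme over $\Z_{(n)}$ of triples $(E,\alpha,G)$, where $(E,\alpha)$ is a point of $B$ and $G\subset E$ is a finite flat subgroup of order $n$. We use the following facts \cite[V.1]{DeRa}. The scheme $B_n$ is regular and finite over $B$, and its generic fiber is geometrically connected. Its special fiber is reduced and has two geometric components. On the first, $G$ is the kernel of Frobenius, and this component maps isomorphically to $B_{\F_n}$. On the second, $G$ is generically \'etale.

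Let $\psi:E\to E'=E/G$ be the quotient map, and put $\alpha'(\zeta,a)=\psi(\alpha(\zeta^{-1},a))$. Since $n\equiv-1\pmod4$, the isomorphism $\alpha'$ is compatible with the Weil pairing. Let $\Sigma^\circ\to B_n$ be the universal curve $E$, and define
\[
f:\Sigma^\circ\to\mathcal X^\circ,\qquad (E,\alpha,G,x)\mapsto\big((E,\alpha,x),(E',\alpha',\psi(x))\big).
\]
This morphism is finite, because its first component is. When $G$ is the kernel of Frobenius we have $(E',\alpha')=(E^{(n)},\alpha^{(n)})$, since Frobenius acts on $\mu_4$ by inversion. So $f$ maps the first component of $\Sigma^\circ_{\F_n}$ isomorphically onto $\Gamma_{\Fr}\cap\mathcal X^\circ$.

Forgetting $\alpha$ and $x$ gives a morphism $h:\Sigma^\circ_\Q\to C$. Choose an integral proper $\Z_{(n)}$-scheme $\Sigma$, containing $\Sigma^\circ$ as a dense open subscheme, such that $f$ and $h$ extend to $f:\Sigma\to\mathcal X$ and $h:\Sigma_\Q\to C$. As $\Sigma^\circ$ is proper over $\mathcal X^\circ$, we have $f^{-1}(\mathcal X^\circ)=\Sigma^\circ$. Our family of one-cycles is
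\[
Z=(h,f)_*[\Sigma_\Q]\in\CH^3(C\times X).
\]

The cohomology of $C\times X$ is torsion-free, so $\Pi Z$ is homologically trivial with $\Z_\ell$-coefficients. Moreover $H^5(C\times X)=H^1(C)\otimes H^4(X)$. Applying $\pi$ to $\AJ(\Pi Z)$ thus gives an integral class
\[
e\in H^1\big(\Q,\Hom(T_\ell J,L)\big),
\]
whose image in $\mathsf H(J)$ is $\delta(Z)$.

\subsection{Evaluation at a cuspidal point}
Consider the modular unit $u=n^{12}\Delta(n\tau)/\Delta(\tau)$ on $C$. Its divisor is $(n-1)\big((\infty)-(0)\big)$. Since $\ell\mid n-1$, its Kummer class extends to a class $\kappa\in H^1(C_\Q,\mu_\ell)$. The image of $\kappa$ in $H^1(C,\mu_\ell)=J[\ell]$ is, up to sign, the rational point
\[
\xi=\tfrac{n-1}{\ell}\big((\infty)-(0)\big).
\]
Reducing $e$ modulo $\ell$ and evaluating at $\xi$ gives a class $e(\xi)\in H^1(\Q,L/\ell L)$.

\begin{pro}\label{P:ramified}
The class $e(\xi)$ has non-zero restriction to the inertia group at $n$.
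\end{pro}

\begin{proof}
Put
\[
y=\operatorname{pr}_{X*}\big(\cl(Z)\cup\operatorname{pr}_C^*\kappa\big)\in H^5(X_\Q,\Z/\ell(3)).
\]
Since $H^5(X)=0$, it has an image $\bar y\in H^1(\Q,H^4(X,\Z/\ell(3)))$. Replacing $Z$ by $\Pi Z$ replaces $\bar y$ by $m\pi\bar y$. By multiplicativity of the Hochschild--Serre spectral sequence, it follows that $e(\xi)=\pm m\pi\bar y$.

Let $\mathcal O$ be a strict henselization of $\Z_{(n)}$, with fraction field $F$, so that the Galois group of $F$ is the inertia group at $n$. It acts trivially on $H^*(X,\Z/\ell)$. As $X$ has no odd cohomology, cup product with the Kummer class $(n)$ is an isomorphism
\[
H^4(\mathcal X_{\overline\F_n},\Z/\ell(2))=H^4(\mathcal X_{\mathcal O},\Z/\ell(2))\xrightarrow{\ \sim\ }H^5(X_F,\Z/\ell(3)).
\]
Its inverse is, up to sign, the boundary map $\partial$ of the localization sequence. So it suffices to show that $\pi\partial y\ne0$.

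We compute $\partial y$ in \'etale Borel--Moore homology over $\mathcal O$. By the projection formula, $y=f_*(h^*\kappa\cap[\Sigma_F])$, and $\partial$ commutes with proper push-forward. The class $\partial(h^*\kappa\cap[\Sigma_F])$ lies in the top homology of the surface $\Sigma_{\overline\F_n}$, which is free over $\Z/\ell$ on the irreducible components $\Gamma$. Therefore
\[
\partial y=\sum_\Gamma a_\Gamma\cl(f_*[\Gamma]),\qquad a_\Gamma\in\Z/\ell.
\]
The coefficient $a_\Gamma$ can be computed near the generic point of $\Gamma$. If $\Sigma$ is smooth over $\mathcal O$ there, then $a_\Gamma$ is the residue of the Kummer class of $u$, namely $\pm\operatorname{ord}_\Gamma(u)$.

The components that do not meet $\Sigma^\circ$ map outside $\mathcal X^\circ$. Their contributions are killed by $\pi$, by Lemma \ref{L:frob}(1). There remain the two components of $\Sigma^\circ_{\overline\F_n}$, along which $\Sigma$ is generically smooth over $\mathcal O$. Let $\omega$ and $\omega'$ be local generators of the invariant differentials of $E$ and $E'$, and write $\psi^*\omega'=a\omega$. Then
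\[
u=\frac{\Delta(E',\omega')}{\Delta(E,\psi^*\omega')}=a^{12}\cdot(\text{unit}).
\]
Along the second component $\psi$ is generically \'etale, so $a$ is a unit. Along the first, the dual of $\psi$ is generically \'etale, so $a$ is $n$ times a unit. The orders of $u$ are thus $0$ and $12$. Consequently
\[
\pi\partial y=\pm12\,\pi\cl(\Gamma_{\Fr}),
\]
which is non-zero by Lemma \ref{L:frob}(2).
\end{proof}

\subsection{Passing to a simple factor}

\begin{pro}\label{P:factor}
There is an absolutely simple abelian subvariety $P\subseteq J$ such that $\delta(Z)$ has non-zero restriction to $\mathsf H(P)$, and $\ell\le(1+\sqrt p)^{2\dim P}$.
\end{pro}

\begin{proof}
Let $\theta=\mathrm T_p-1-p\in\End(J)$, where $\mathrm T_p$ is the Hecke operator. There is a Galois stable decomposition $T_\ell J=M\oplus M'$, with $\theta$ topologically nilpotent on $M$ and invertible on $M'$. The operator $\mathrm T_p$ multiplies each cusp by $1+p$. So $\theta\xi=0$, and $\xi\in M/\ell M$. By Proposition \ref{P:ramified}, the restriction $e_M\in H^1(\Q,\Hom(M,L))$ of $e$ is non-zero.

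We claim that this group is torsion-free. Its $\ell$-torsion is a quotient of the space of Galois equivariant maps $M/\ell M\to L/\ell L$. The Eichler--Shimura relation $\sigma_p^2-\mathrm T_p\sigma_p+p=0$ gives
\begin{equation}\label{E:ES}
(\sigma_p-1)(\sigma_p-p)=\theta\sigma_p\quad\text{on }T_\ell J.
\end{equation}
The left-hand side is therefore nilpotent on $M/\ell M$. It is invertible on $L/\ell L$ by Lemma \ref{L:aux}. So every equivariant map is zero, and the claim follows. In particular, $e_M$ remains non-zero with $\Q_\ell$-coefficients.

Since $n$ is prime, $J$ is isogenous over $\Q$ to a product of absolutely simple abelian subvarieties that are stable under the Hecke operators (\cite{ribet}; see also \cite[II.10]{mazur}). The space $M\otimes\Q_\ell$ is the direct sum of its intersections with their rational Tate modules. Choose one of these subvarieties, $P$, such that $e$ is non-zero on $(M\otimes\Q_\ell)\cap(T_\ell P\otimes\Q_\ell)$. Then $\delta(Z)$ has non-zero restriction to $\mathsf H(P)$.

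This intersection is in particular non-zero, so $\theta$ is not invertible on $T_\ell P$. Let $\chi_P$ be the characteristic polynomial of $\sigma_p$ on $T_\ell P$. By \eqref{E:ES}, $\ell$ divides $\chi_P(1)\chi_P(p)=p^{\dim P}\chi_P(1)^2$. So $\ell$ divides $\chi_P(1)=\#P(\F_p)$, which is at most $(1+\sqrt p)^{2\dim P}$.
\end{proof}

\subsection{Main theorem}

\begin{teo}\label{T:main}
Let $Y$ be a smooth projective variety over $\Qb$. Suppose there are correspondences $\Theta$ from $X$ to $Y$ and $\Theta'$ from $Y$ to $X$, defined over $\Qb$ and inducing maps
\[
\CH^3(X)\xrightarrow{\Theta_*}\CH^i(Y)\xrightarrow{\Theta'_*}\CH^3(X),
\]
such that $\Theta'\circ\Theta$ acts on $H^{4,0}(X)$ by a non-zero integer. Let $\ell$ and $n$ be as above. Then $J_0(n)$ has an absolutely simple abelian subvariety $P$ with
\[
\dim P\ge\frac{\log\ell}{2\log(1+\sqrt p)}
\]
and with the following property. For every algebraically closed field $k\supseteq\Qb$, there is a surjective homomorphism $\A^i(Y_k)\to P(k)/P(\Qb)$ that kills every class parameterized by a smooth connected projective variety $T$ with $\Hom(\Alb T,P_k)=0$.
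\end{teo}

\begin{proof}
Take $P$ from Proposition \ref{P:factor} and $\phi$ from Proposition \ref{P:phi}, and consider $\phi\circ\Theta'_*$. By parts (1) and (3) of Proposition \ref{P:phi}, it sends $\Theta_*Z_*b$ to $rb$ for all $b\in P(k)$, with $r\ne0$ fixed. So it is surjective. Since $\Theta'$ takes families over $T$ to families over $T$, the vanishing follows from part (2).
\end{proof}

\begin{cor}\label{C:genus}
Let $Y$ and $i$ be as in Theorem \ref{T:main}, and suppose $k\ne\Qb$. Then $\A^i(Y_k)/\A^i_g(Y_k)$ has infinite rank for every $g$.
\end{cor}

\begin{proof}
For each large $\ell$ there is a suitable prime $n$, by Dirichlet's theorem. So we can arrange that $\dim P>g$. The homomorphism of Theorem \ref{T:main} then kills $\A^i_g(Y_k)$, and its target is a non-zero $\Q$-vector space. Conclude by Remark \ref{R:rank}.
\end{proof}

\begin{exa}\label{E:powers}
The theorem applies to $Y=X$ and $i=3$. It also applies to $Y=E^d$ and $3\le i\le d-1$, where $E$ is the curve $y^2=x^3-x$.

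Indeed, $S$ has Picard number $20$. By \cite{SI}, it has a dominant rational map to the Kummer surface $S'$ of a product $E_1\times E_2$ of isogenous CM elliptic curves. Their CM field is the endomorphism algebra of the Hodge structure $\mathsf t$, which is $\Q(\iota)=\Q(\sqrt{-1})$. So $E_1$ and $E_2$ are isogenous to $E$. We obtain generically finite dominant rational maps
\[
a:X\dashrightarrow S'\times S',\qquad b:E^4\dashrightarrow S'\times S',
\]
which we may take to be defined over $\Qb$. The correspondences $\Theta=b^*a_*$ and $\Theta'=a^*b_*$ compose to $\deg a\cdot\deg b$ on $H^{4,0}(X)$. This settles the case $d=4$.

In general write $E^d=E^4\times E^{i-3}\times E^{d-1-i}$. Send a cycle $z$ on $E^4$ to $z\times\{0\}\times E^{d-1-i}$. A left inverse is given by restriction to $E^4\times E^{i-3}\times\{0\}$, followed by push-forward to $E^4$.
\end{exa}

This completes the proofs of Theorem \ref{T:B} and Theorem \ref{T:A}(1).

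\section{Very general K3 surfaces}\label{S:K3}

In this last section we deform the cycles of \S\ref{S:graphs}. This shows that the phenomenon is not confined to varieties with complex multiplication.

\subsection{Deforming graphs of isogenies}
An \emph{elliptic family} on a K3 surface $S_1$ is an elliptic curve $\mathcal E_1\to B_1$ with non-constant $j$-invariant, over a smooth connected curve, together with a morphism $\rho_1:\mathcal E_1\to S_1$. Suppose we are given elliptic families on $S_1$ and $S_2$. An \emph{isogeny curve} is a smooth connected curve $T$ with dominant morphisms $b_a:T\to B_a$ and an isogeny $\psi:b_1^*\mathcal E_1\to b_2^*\mathcal E_2$. Each point $\tau\in T$ defines a one-cycle
\[
\gamma_\tau=(\rho_1,\rho_2\circ\psi_\tau)_*[\mathcal E_{1,b_1(\tau)}]
\]
on $S_1\times S_2$. Let $N\subseteq\CH^3(S_1\times S_2)$ be the subgroup generated by the curves contained in $D\times S_2$ or $S_1\times D$, for some rational curve $D$.

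\begin{dfn}
A pair of elliptic families is \emph{unbounded} if for every $g$ there are an isogeny curve $T$ and points $\tau,\tau'\in T$ such that $\gamma_\tau-\gamma_{\tau'}$ has infinite order modulo $\A^3_g(S_1\times S_2)+N$.
\end{dfn}

The classes $\gamma_\tau-\gamma_{\tau'}$ generate the image of the Jacobian of the completion of $T$. So we are free to shrink $T$, $B_1$ and $B_2$.

\begin{exa}\label{E:seed}
Two copies of the elliptic fibration of $S_\CC$ form an unbounded pair. Indeed, $(B_n)_\CC$ is an isogeny curve, and a general fiber of $Z$ over $C$ is a sum of a fixed number of cycles $\gamma_\tau$. So the differences $\gamma_\tau-\gamma_{\tau'}$ generate a group containing $Z_*J(\CC)$. When $\dim P>g$, the map $\phi$ of Proposition \ref{P:phi} is non-zero on this group, kills $\A^3_g+N$, and has torsion-free target.
\end{exa}

Recall that $R=\CC[[t]]$ and $K=\CC((t))$.

\begin{lem}\label{L:deform}
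For $a=1,2$, suppose we are given:
\begin{itemize}
\item a smooth quasi-projective $R$-scheme $\mathcal S_a$, whose generic fiber is a K3 surface, and whose special fiber is the complement of finitely many rational curves in a K3 surface $S_a$;
\item an elliptic curve $\mathcal E_a$ over a connected smooth $R$-curve $\mathcal B_a$ with connected special fiber, and a family $\mathcal C_a\to\mathcal S_a$ of genus one stable maps over $\mathcal B_a$;
\item a $\mathcal B_a$-morphism $\mathcal C_a\to\mathcal E_a$ that, on each geometric fiber, is an isomorphism on one component and contracts the remaining trees of rational curves.
\end{itemize}
If the genus one components form an unbounded pair of elliptic families on $S_1$ and $S_2$, then they also do so on the geometric generic fibers of $\mathcal S_1$ and $\mathcal S_2$.
\end{lem}

\begin{proof}
After shrinking, each $\mathcal B_a$ is \'etale over the moduli stack of elliptic curves over $R$. Fix $g$, and choose $T$, $\psi$, $\tau$, $\tau'$ on the special fiber as in the definition. Let $\mathcal I\to\mathcal B_1\times_R\mathcal B_2$ parameterize the isogenies of degree $\deg\psi$ from $\mathcal E_1$ to $\mathcal E_2$. Subgroups of a given order form a finite \'etale cover of $\mathcal B_1$, so $\mathcal I$ is \'etale over $\mathcal B_1$, and similarly over $\mathcal B_2$. In particular it is smooth over $R$.

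The curve $T$ maps into one connected component $\mathcal I'$ of $\mathcal I$. By Hensel's lemma, $\tau$ and $\tau'$ lift to points $\tilde\tau,\tilde\tau'\in\mathcal I'(R)$. The curve $\mathcal I'_K$ is smooth and irreducible, and has a rational point. So it is geometrically connected, and $\mathcal I'_\Kb$ is an isogeny curve.

Consider the specialization map, followed by passage to the quotient by $N$:
\[
\operatorname{sp}:\CH^3\big((\mathcal S_1\times_R\mathcal S_2)_\Kb\big)\longrightarrow\CH^3(S_1\times S_2)/N.
\]
It kills the subgroup $N$ of the source, because rational curves specialize to unions of rational curves. It sends $\A^3_g$ into the image of $\A^3_g(S_1\times S_2)$, by Lemma \ref{L:sp}.

We claim that $\operatorname{sp}(\gamma_{\tilde\tau})=\gamma_\tau$. Let $C_a$ and $E_a$ be the pull-backs of $\mathcal C_a$ and $\mathcal E_a$ to $R$ along $\tilde\tau$. Take the graph of the isogeny between the genus one components of the generic fibers, and let $\Gamma$ be its closure in $C_1\times_RC_2$. The cycle of the special fiber of $\Gamma$ pushes forward to the graph of $\psi_\tau$ in $E_1\times_RE_2$. So it consists of that graph, with multiplicity one, together with curves that project into a rational tree in one of the two factors. By stability, the image of each tree in $S_a$ is a union of rational curves. The extra curves therefore map into $N$, which proves the claim.

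The same holds for $\tilde\tau'$. Hence $\gamma_{\tilde\tau}-\gamma_{\tilde\tau'}$ has infinite order modulo $\A^3_g+N$.
\end{proof}

\subsection{Proof of Theorem \ref{T:A}(2)}

\begin{teo}\label{T:K3}
Let $(S_1,S_2)$ be a very general pair of primitively polarized complex K3 surfaces of given degrees $\ge4$. Then $\A^3(S_1\times S_2)/\A^3_g(S_1\times S_2)$ has infinite rank for every $g$.
\end{teo}

\begin{proof}
We start from Example \ref{E:seed} and apply Lemma \ref{L:deform} twice.

(1) The surface $S_\CC$ is the minimal resolution of a Weierstrass model $y^2=x^3+a_8x+a_{12}$ over $\PP^1$. Deform $a_8$ and $a_{12}$ over $R$ so that the discriminant has $24$ simple roots over $\Kb$. Apply the lemma to two copies of the locus where this family is smooth over $R$, with $\mathcal C_a=\mathcal E_a$ the family of smooth fibers. Now choose an isomorphism $\Kb\cong\CC$. We obtain a complex elliptic K3 surface $S'$, with a section $O$ and $24$ nodal fibers, such that two copies of its fibration form an unbounded pair.

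(2) Let $F$ be the fiber class on $S'$. For $r\ge3$, the class $H=O+rF$ is ample and primitive, of degree $2r-2$. Every even degree $\ge4$ arises in this way. We deform the fibers of $S'$ together with $H$, by the method of unramified stable maps of \cite{BHT}.

Fix a nodal fiber, and form a chain of $r-1$ copies of its normalization. Consecutive copies are glued over the node, along different branches. Attach the first copy to $O$, and attach $O$ to a smooth fiber $E_b$. We get an unramified stable map $f_b:C_b\to S'$ of genus one and class $H$, with no automorphisms. Its normal bundle is $\omega_{C_b}$, which has $h^0=h^1=1$.

Since $\operatorname{Def}(S')$ is smooth of dimension $20$, the deformation space of the pair $(S',f_b)$ has dimension at least $20+h^0-h^1=20$. It maps to $\operatorname{Def}(S',H)$, which is smooth of dimension $19$, and the fiber of this map has one-dimensional tangent space. So it is smooth of relative dimension one over $\operatorname{Def}(S',H)$.

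Let $\mathcal S'$ be any deformation of $(S',H)$ over $R$. By the above, the moduli space of stable maps to $\mathcal S'$ has an open subscheme $\mathcal B$ that is smooth over $R$, and whose special fiber is the curve of maps $f_b$. After shrinking $\mathcal B$, contracting the rational trees gives a smooth genus one curve $\mathcal E\to\mathcal B$. Lift a local equation of the zero section of its special fiber. The resulting divisor is \'etale over $\mathcal B$ near the generic point of that section. Replacing $\mathcal B$ by an open subset of this divisor, we get a zero section of $\mathcal E$ extending the given one. These are the data required in Lemma \ref{L:deform}.

Do this for each of the two degrees. Since $R$ has infinite transcendence degree over $\CC$, we can choose the two deformations so that $\operatorname{Spec}K$ maps to the generic point of the product of the two moduli spaces of polarized K3 surfaces. By Lemma \ref{L:deform} and Remark \ref{R:rank}, the conclusion of the theorem holds for the geometric generic fibers. The moduli spaces are irreducible and defined over $\Qb$. So a very general complex pair is obtained from these fibers by a field isomorphism $\Kb\cong\CC$, and such an isomorphism preserves the groups $\A^3$ and $\A^3_g$.
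\end{proof}

\begin{rem}
Taking the two deformations in step (2) to be equal gives the same result for the square of a very general polarized K3 surface of degree at least $4$.
\end{rem}

\end{document}
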